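\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Mh}{\widehat M}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{The critical $Z$-invariant Ising model in polygons:\\ the Cardy--Peschel formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the critical $Z$-invariant Ising model on a periodic isoradial graph, restricted to a large polygon. We expand the logarithm of its partition function up to an error tending to zero. The logarithmic term is the one predicted by Cardy and Peschel in 1988 for central charge $\frac12$. Up to one contribution per corner, the constant term is an explicit function of the Schwarz--Christoffel parameters. The polygon need not be convex, and its sides may follow any direction of the period lattice. The proof rests on the double zero which the Ising characteristic polynomial shares with that of the Laplacian.
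\end{abstract}

\section{Introduction}

In \cite{CP}, Cardy and Peschel predicted that the corners of a critical system leave a universal trace in its partition function $Z$. In a polygon of size $L$, a corner of angle $\omega$ should contribute
\[
\frac{\mathsf c}{24}\Bigl(\frac\pi\omega-\frac\omega\pi\Bigr)\log L
\]
to $\log Z$, where $\mathsf c$ is the central charge. In this paper we prove this prediction for the Ising model, for which $\mathsf c=\frac12$, and we also find the next term.

Let $G$ be an isoradial graph, periodic under a lattice $\Lambda\subset\RR^2$, and equipped with the critical $Z$-invariant coupling constants \cite{Bax86,BdT}. Definitions are recalled in Section~\ref{sec:model}. This class contains the critical square, triangular and honeycomb lattices.

A \emph{lattice polygon} is the interior $\Omega$ of a simple polygon whose $p$ vertices belong to $\Lambda$. At its $j$-th vertex it coincides with a translate of an infinite wedge $W_j$, of angle $\omega_j\in(0,2\pi)$. Its $j$-th side has length $\ell_j$ and inward unit normal $n_j$. By the Schwarz--Christoffel formula, a conformal map $F$ from the unit disc onto $\Omega$ satisfies
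\begin{equation}\label{eq:SC}
|F'(z)|=A_0\prod_{j=1}^p|z-z_j|^{\beta_j},\qquad \beta_j=\frac{\omega_j}\pi-1,\qquad |z_j|=1 .
\end{equation}
We set
\[
A_j=A_0\prod_{k\ne j}|z_j-z_k|^{\beta_k},\qquad
\mathcal E(\Omega)=2\log A_0+\sum_{j=1}^p\Bigl(\frac\pi{\omega_j}-1\Bigr)\log A_j .
\]
The number $\mathcal E(\Omega)$ does not depend on the choice of $F$, see Section~\ref{sec:det}.

For an integer $L\ge1$, let $G_L$ consist of the vertices and edges of $G$ contained in $L\overline\Omega$. Let $Z_L$ be its Ising partition function, with free boundary conditions. Our main result is the following.

\begin{thm}\label{thm:main}
There exist a number $f_0$, a function $f_1$ of the direction and a function $f_2$ of the wedge, depending only on $G$ and $\Lambda$, with the following property. For every lattice polygon $\Omega$ there is $\varepsilon>0$ such that
\begin{align*}
\log Z_L={}&f_0|\Omega|L^2+L\sum_j\ell_jf_1(n_j)
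+\frac1{48}\sum_j\Bigl(\frac\pi{\omega_j}-\frac{\omega_j}\pi\Bigr)\log L\\
&+\frac{\mathcal E(\Omega)}{48}+\sum_jf_2(W_j)+O(L^{-\varepsilon}).
\end{align*}
\end{thm}

The functions $f_1$ and $f_2$ are not universal, and we do not compute them. For an $\ell_1\times\ell_2$ rectangle, $e^{\mathcal E/48}$ is a constant times $\ell_1^{1/8}\eta(i\ell_2/\ell_1)^{-1/4}$, where $\eta$ is Dedekind's function. This is the prediction of Kleban and Vassileva \cite{KV}. The case of $+$ boundary conditions follows by duality, see Remark~\ref{rem:plus}.

Expansions of this kind are known for the determinant of the discrete Laplacian, and hence for spanning trees. Kenyon \cite{Ken} treated rectilinear polygons. Finski \cite{Fin}, Greenblatt \cite{Gre}, and Izyurov and Khristoforov \cite{IK} extended his work to more general domains and surfaces. For the Ising model, exact computations are available on tori \cite{FF,KSW} and on rectangles of the square lattice \cite{Bax17,Huc}. The corner term has been checked numerically \cite{WIG}, and the stress-energy tensor is studied in \cite{CGS}. We know of no earlier proof for general polygons, even rectilinear ones in $\ZZ^2$.

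Our starting point is the theorem of Boutillier and de Tili\`ere \cite{BdT}: the characteristic polynomial of the model is proportional to that of the Laplacian, and so has a single double zero on the unit torus. They obtain asymptotics on large tori by isolating the kernel at this zero. We carry this idea over to domains with boundary, using the Kac--Ward operator. Three difficulties have to be overcome.
\begin{enumerate}
\item The Fourier transform no longer diagonalizes the operator. We use the comparison with the Laplacian in the form of an operator inequality, which can be localized (Proposition~\ref{prop:symbol}).
\item The sides are not axes of symmetry of $G$, so that there is no method of images. The double zero forces a half-plane operator to have index one, and this yields exactly one boundary condition in the limit (Lemma~\ref{lem:half}).
\item There is no underlying random walk, and the limiting eigenfunctions can blow up at reflex corners. We prove a scale invariant estimate which is insensitive to corners (Lemma~\ref{lem:stab}).
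\end{enumerate}
Together these give Theorem~\ref{thm:conv}: the rescaled inverse Kac--Ward operator converges in norm, at a polynomial rate, to the inverse of a Dirac operator.

Several tools are borrowed. Passing from heat traces to discrete determinants follows \cite{CJK,IK}. Lemma~\ref{lem:lis} is essentially due to Lis \cite{Lis14}, and the Kac--Ward form of the theorem of \cite{BdT} is due to Cimasoni \cite{Cim}. The limiting boundary condition is that of Berry and Mondragon \cite{BM}, which is familiar from the Ising observables of \cite{CS}. For this condition in wedges see \cite{LO}. Correctors and boundary layers are standard devices of periodic homogenization.

\medskip\noindent\textbf{Outline of the paper}
\begin{description}
\item[Section \ref{sec:model}:] The model, the Kac--Ward operator, and its comparison with the Laplacian.
\item[Section \ref{sec:asym}:] Statement of Proposition~\ref{prop:dirac} and Theorem~\ref{thm:conv}. Proof of Theorem~\ref{thm:main}.
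\item[Section \ref{sec:dirac}:] Proof of Proposition~\ref{prop:dirac}.
\item[Section \ref{sec:conv}:] Proof of Theorem~\ref{thm:conv}.
\end{description}
The letters $c,C$ denote positive constants which may depend on $G$ and $\Omega$. We identify $\RR^2$ with $\CC$. Scalar products are antilinear in the first variable.

\section{The critical $Z$-invariant Ising model}\label{sec:model}

\subsection{The Kac--Ward operator}

Consider an edge-to-edge tiling of the plane by rhombi of side $1$, with vertices coloured alternately black and white, and suppose that the coloured tiling is $\Lambda$-periodic. The black vertices and black diagonals form a \emph{periodic isoradial graph} $G$. Let $\theta_e\in(0,\frac\pi2)$ be the half-angle, at an endpoint of $e$, of the rhombus containing $e$. The \emph{critical coupling constants} $J_e$ are given by
\[
x_e:=\tanh J_e=\tan(\theta_e/2),
\]
and $Z_L$ is the sum of $\exp(\sum_{e=ww'}J_e\sigma_w\sigma_{w'})$ over all $\sigma\in\{\pm1\}^{V(G_L)}$, where $e$ runs over the edges of $G_L$.

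An oriented edge $e$ goes from $e_-$ to $e_+$, with $e_+-e_-=2\cos\theta_e\,e^{i\alpha_e}$. Its reversal is $\bar e$. Set $T_{e,e'}=\sqrt{x_ex_{e'}}\,e^{i\angle(e,e')/2}$ if $e_+=e'_-$ and $e'\neq\bar e$, where $\angle(e,e')\in(-\pi,\pi)$ is the turning angle. Set $T_{e,e'}=0$ otherwise. The Kac--Ward formula \cite{KW,Lis16} states that on a finite plane graph with straight edges, $\det(1-T)$ is the square of the generating function of even subgraphs, with weights $x_e$.

On functions of the oriented edges, define
\[
(S\psi)(e)=\psi(\bar e),\qquad B=ST,\qquad M=S(1-T)=S-B .
\]
For a closed set $X$, let $M_X$ be the submatrix of $M$ indexed by the edges contained in $X$, and write $M_L=M_{L\overline\Omega}$. The high temperature expansion gives
\begin{equation}\label{eq:KW}
\log Z_L=|V(G_L)|\log2+\sum_{e\in E(G_L)}\log\cosh J_e+\tfrac14\log\det M_L^2 .
\end{equation}

The operator $B$ has one block for each vertex. If the edges leaving a vertex have directions $\alpha_1<\dots<\alpha_d<\alpha_1+2\pi$, then this block is
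\begin{equation}\label{eq:B}
B_{jk}=-i\operatorname{sgn}(k-j)\sqrt{x_jx_k}\,e^{i(\alpha_k-\alpha_j)/2}.
\end{equation}
Thus $B$ and $M$ are Hermitian. Let
\[
u(e)=\sqrt{\sin\theta_e},\qquad v(e)=e^{-i\alpha_e}\sqrt{\sin\theta_e}.
\]

\begin{lem}\label{lem:lis}
Each block of $B$ has $1$ and $-1$ as simple eigenvalues, with eigenvectors $u$ and $v$. Its other eigenvalues lie in $(-1,1)$.
\end{lem}

\begin{proof}
Put $q_j=\sqrt{x_j}e^{i\alpha_j/2}\psi_j$ and $p_j=\sum_{k>j}q_k-\sum_{k\le j}q_k$, so that $p_d=-p_0$. The equation $B\psi=\lambda\psi$ reads $(\lambda-ix_j)p_j=(\lambda+ix_j)p_{j-1}$. A real $\lambda\ne0$ is therefore an eigenvalue exactly when $2\sum_j\arctan(x_j/\lambda)\in\pi+2\pi\ZZ$, and it is then simple. Since $\sum_j\theta_j=\pi$, this holds for $\lambda=\pm1$ and fails for $|\lambda|>1$.

Consecutive rhombi share a side, so that $\alpha_{j-1}+\theta_{j-1}=\alpha_j-\theta_j$. For $\lambda=\pm1$ the solution is thus $p_j=e^{\pm i(\alpha_j+\theta_j)/2}$, which gives multiples of $u$ and $v$.
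\end{proof}

Since $Su=u$ and $Sv=-v$, we have $Mu=Mv=0$. We also get $\|M\|\le2$, and
\begin{equation}\label{eq:accretive}
2\Re\langle S\psi,M\psi\rangle=\|M\psi\|^2+\|\psi\|^2-\|B\psi\|^2\ \ge\ \|M\psi\|^2 .
\end{equation}
Finally, by \eqref{eq:B}, the antilinear involution $(\mathcal C\psi)(e)=e^{-i\alpha_e}\overline{\psi(e)}$ anticommutes with every $M_X$. It exchanges $u$ and $v$.

\subsection{Comparison with the Laplacian}

Fix a basis $y_1,y_2$ of $\Lambda$, with half-open parallelogram $Q$. The \emph{cell} $y\in\Lambda$ consists of the $m$ oriented edges starting in $y+Q$. A function on oriented edges becomes a map $\psi:\Lambda\to\CC^m$, and
\[
(M\psi)(y)=\sum_{h\in\Lambda}M_h\psi(y+h),\qquad \Mh(k)=\sum_{h\in\Lambda}M_he^{ik\cdot h},
\]
where the sums are finite. The variable $k$ lives on the dual torus, and $\det\Mh$ is the \emph{characteristic polynomial}.

The vectors $u,v\in\CC^m$ are orthogonal and have the same norm. We identify $\CC^2$ with their span through $(a,b)\mapsto(au+bv)/|u|$, and we let $P$ be the orthogonal projection onto it. The \emph{Dirac operator} acts on $\Phi=(a,b):\RR^2\to\CC^2$ by
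\[
D\Phi=(-2\partial b,\ 2\bar\partial a),\qquad\text{so that } D^2=-\Delta .
\]
The next proposition contains the double zero of \cite{BdT,Cim}. We give a proof because we need the kernel as well.

\begin{prop}\label{prop:symbol}$\,$
\begin{enumerate}
\item $\Mh(k)$ is invertible for $k\ne0$, and $\ker\Mh(0)=\CC^2$.
\item Let $\mathcal D=\sum_hM_h\,(h\cdot\nabla)$ and $\kappa=|Q|/|u|^2$. Then $P\mathcal D\Phi=\kappa D\Phi$ for every smooth $\Phi:\RR^2\to\CC^2$. The two eigenvalues of $\Mh(k)$ which vanish at $0$ are $\pm\kappa|k|+O(|k|^2)$.
\item The Fourier coefficients of $\Mh^{-1}$ are $O(1/(1+|y|))$, and for $\psi\in\ell^2$,
\begin{equation}\label{eq:laplace}
\|\psi-P\psi\|^2+\sum_{i=1,2}\|\psi(\cdot+y_i)-\psi\|^2\le C\|M\psi\|^2 .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
If $a,b$ are functions on vertices and $\psi(e)=a(e_-)u(e)+b(e_-)v(e)$, then
\begin{equation}\label{eq:grad}
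(M\psi)(e)=\bigl(a(e_+)-a(e_-)\bigr)u(e)-\bigl(b(e_+)-b(e_-)\bigr)v(e).
\end{equation}

\emph{Part 1.} Suppose that $\psi(y)=e^{ik\cdot y}\psi_0$ satisfies $S\psi=B\psi$. Then $|B\psi_0|=|\psi_0|$, so that $\psi$ has the above form by Lemma~\ref{lem:lis}. The vanishing of \eqref{eq:grad} at both $e$ and $\bar e$ forces $a$ and $b$ to be constant.

\emph{Part 2.} It is enough to take $\Phi$ affine. Then $\mathcal D\Phi$ is the image under $M$ of $y\mapsto\Phi(y)$. Evaluating $\Phi$ at $e_-$ instead of $y$ adds a periodic function, which is harmless since $P\Mh(0)=0$. We may thus use \eqref{eq:grad}, which becomes
\[
2\cos\theta_e\sqrt{\sin\theta_e}\,\bigl(e^{i\alpha_e}\partial a+e^{-i\alpha_e}\bar\partial a-\partial b-e^{-2i\alpha_e}\bar\partial b\bigr).
\]
Summing over a cell, we have
\[
\sum\sin2\theta_e=2|Q|,\qquad\sum e^{i\alpha_e}\sin2\theta_e=0,\qquad\sum e^{2i\alpha_e}\sin2\theta_e=0 .
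\]
Indeed, $\sin 2\theta_e$ is the area of a rhombus, the second sum is odd under reversal, and the third telescopes around each vertex. Taking scalar products with $u$ and $v$ gives $P\mathcal D\Phi=\kappa D\Phi$. The claim on eigenvalues is first order perturbation theory.

\emph{Part 3.} By Parts 1 and 2, $|\Mh(k)w|\ge c|k||w|$ for $w\in\CC^m$. Moreover
\[
|w-Pw|\le C|\Mh(0)w|\le C|\Mh(k)w|+C|k||w|.
\]
Parseval's identity gives \eqref{eq:laplace}. The derivatives of order $j$ of $\Mh^{-1}$ are $O(|k|^{-1-j})$. A smooth dyadic piece $|k|\asymp2^{-n}$ therefore contributes $O(2^{-n}(1+2^{-n}|y|)^{-2})$ to the coefficient at $y$, and we sum over $n$.
\end{proof}

\section{Asymptotics of the partition function}\label{sec:asym}

\subsection{The Dirac operator of a polygon}

Let $X$ be a polygon or a wedge, and let $r(x)$ be the distance from $x$ to its vertices. Define $D_X$ as $D$ acting on those $\Phi=(a,b)\in L^2(X;\CC^2)$ such that $D\Phi\in L^2$, $\Phi$ is $L^4$ near the vertices, $\Phi$ is locally $H^1$ up to the boundary elsewhere, and
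\begin{equation}\label{eq:bc}
b=na\quad\text{on each side, where $n\in\CC$ is the inward unit normal.}
\end{equation}

\begin{prop}\label{prop:dirac}$\,$
\begin{enumerate}
\item $D_\Omega$ is self-adjoint and has a bounded inverse $R$. Some power $R^N$ is Hilbert--Schmidt. A normalized eigenfunction $\Phi$ with eigenvalue $\lambda$ extends smoothly across each open side by reflection, and
\begin{equation}\label{eq:reg}
|\nabla^j\Phi|\le C(1+|\lambda|)^C\,r^{-1/4-j},\qquad j=0,1,2 .
\end{equation}
\item Let $\fa(\omega)=\frac1{24}(\frac\omega\pi-\frac\pi\omega)$ and $\fa_\Omega=\sum_j\fa(\omega_j)$. As $s\to0$,
\[
\Theta(s):=\Tr e^{-sD_\Omega^2}=\frac{|\Omega|}{2\pi s}+\fa_\Omega+O(e^{-c/s}).
\]
\item Let $Y(s)=\int_s^\infty\Theta(s')\frac{ds'}{s'}-\frac{|\Omega|}{2\pi s}+\fa_\Omega\log s$. There is a universal function $H$ such that, as $s\to0$,
\[
Y(s)=-\frac{\mathcal E(\Omega)}{12}+\sum_jH(\omega_j)+O(e^{-c/s}).
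\]
\end{enumerate}
\end{prop}

Up to a multiple of $\fa_\Omega$, the number $-Y(0^+)$ is the logarithm of the zeta-regularized determinant of $D_\Omega^2$.

To compare $M_L$ with $D_\Omega$, set $\delta=1/L$. We identify $\psi:\Lambda\to\CC^m$ with the step function equal to $\psi(y)$ on $\delta(y+Q)$. The functions on oriented edges of $G_L$ then form a subspace $\mathcal H_L$ of $\mathcal H=L^2(\RR^2;\CC^m)$. The space $L^2(\Omega;\CC^2)$ is also a subspace of $\mathcal H$. Let $D_L=(\kappa\delta)^{-1}M_L$ and $R_L=D_L^{-1}$. We extend $R_L$ and $R$ by zero on the orthogonal complements.

\begin{thm}\label{thm:conv}
There is $\varepsilon_0>0$ such that $\|R_L-R\|\le C\delta^{\varepsilon_0}$ in the operator norm of $\mathcal H$.
\end{thm}

Proposition~\ref{prop:dirac} and Theorem~\ref{thm:conv} are proved in Sections~\ref{sec:dirac} and~\ref{sec:conv}. We first explain how they imply Theorem~\ref{thm:main}.

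\subsection{Local functionals}

A function $w$ of closed sets $X\subset\RR^2$ has \emph{range} $K\ge1$ if it depends only on the intersection of $X$ with the ball $B(0,K)$, and vanishes when this intersection is empty.

\begin{lem}\label{lem:local}
There are numbers $c_0$, $c_1(n)$, $c_2(W)$, linear in $w$ and independent of $\Omega$, such that for $L\ge CK$,
\begin{equation}\label{eq:local}
\sum_{y\in\Lambda}w(L\overline\Omega-y)=c_0|\Omega|L^2+L\sum_j\ell_jc_1(n_j)+\sum_jc_2(W_j).
\end{equation}
The coefficients occurring here satisfy $|c_i|\le CK^i\sup|w|$.
\end{lem}

\begin{proof}
For $w(X)=\mathbf 1_{0\in X}$ this is Pick's formula, whose constant term is $1=\sum_j\frac{\pi-\omega_j}{2\pi}$. After subtracting a multiple of this function, only the points $y$ within distance $K$ of $\partial(L\Omega)$ contribute.

Cut the $K$-neighbourhood of each side into half-open slices orthogonal to that side, each one primitive period long. Apart from the first and last $K'=\lceil CK\rceil$ slices, all give the same contribution, which depends only on $n_j$. This defines $c_1$. The remaining points lie near the vertices, and their contribution at a vertex depends only on $W_j$ and $K'$. Subtract from it the contribution of $K'$ regular slices of each adjacent side. The result does not change when $K'$ increases, and defines $c_2(W_j)$. The bounds follow by counting points.
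\end{proof}

We call an expression of the form \eqref{eq:local} a \emph{local term}. For large $L$, the first two terms of \eqref{eq:KW} are local. If $\varphi$ is a polynomial of degree $k$, the trace of $\varphi(M_X)$ over the cell $0$ has range $C(k+1)$ and is at most $m\sup_{[-2,2]}|\varphi|$ in modulus.

Now let $\varphi$ be entire, and write $\varphi(2\cos\vartheta)=\sum_{k\ge0}\varphi_k\cos k\vartheta$. Applying Lemma~\ref{lem:local} to each Chebyshev polynomial gives
\begin{equation}\label{eq:cheb}
\Tr\varphi(M_L)=\mathcal Q_\varphi(L)+O\Bigl(\sum_{k\ge cL}k^2|\varphi_k|\Bigr),
\end{equation}
where $\mathcal Q_\varphi$ is a local term.

For $\varphi(\lambda)=e^{-t\lambda^2}$ we write $\mathcal Q_t$ instead of $\mathcal Q_\varphi$. In this case the odd coefficients vanish and $|\varphi_{2k}|\le2e^{-2t}I_k(2t)$, where $I_k$ is the modified Bessel function. The number $e^{-2t}I_k(2t)$ is a transition probability of the continuous time random walk on $\ZZ$, and is at most $\exp(-c\min(k,k^2/t))$. Hence, for each $\varepsilon>0$,
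\begin{equation}\label{eq:short}
\Tr e^{-tM_L^2}=\mathcal Q_t(L)+O(L^{-10})\qquad\text{uniformly for }1\le t\le L^{2-\varepsilon/2}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

\emph{Step 1: long times.} Put $s=\kappa^2t/L^2$, so that $tM_L^2=sD_L^2$. We claim that, for $\varepsilon>0$ small enough,
\begin{equation}\label{eq:long}
\bigl|\Tr e^{-tM_L^2}-\Theta(s)\bigr|\le C\delta^\varepsilon e^{-cs}\qquad\text{for }s\ge\delta^\varepsilon .
\end{equation}
Let $\mu_n$ and $\mu_n^L$ be the singular values of $R$ and $R_L$, in decreasing order. The two traces are the sums of $e^{-s/\mu^2}$ over these sequences, and $|\mu_n-\mu_n^L|\le C\delta^{\varepsilon_0}$ by Theorem~\ref{thm:conv}.

Since $R^N$ is Hilbert--Schmidt, at most $C\delta^{-2N\varepsilon}$ indices satisfy $\mu_n>\delta^\varepsilon$. By the mean value theorem, each contributes at most $C\delta^{\varepsilon_0}s^{-1/2}e^{-cs}$ to the difference. For the other indices $\mu_n^L\le2\delta^\varepsilon$. As $R_L$ has rank $O(L^2)$, they contribute at most $C(L^2+\Theta(s/2))\exp(-s\delta^{-2\varepsilon}/4)$ in total. This proves \eqref{eq:long} whenever $(2N+2)\varepsilon\le\varepsilon_0$. We fix such an $\varepsilon<1$.

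\emph{Step 2: matching.} Consider the polynomial in $L$, of degree at most two,
\[
q_t(L)=\mathcal Q_t(L)-\frac{|\Omega|L^2}{2\pi\kappa^2t}-\fa_\Omega .
\]
For large $t$, let $L_t=\lceil t^{1/(2-\varepsilon/2)}\rceil$. At the three values $L=L_t,2L_t,3L_t$ we have $s\asymp L^{-\varepsilon/2}$. Thus \eqref{eq:short}, \eqref{eq:long} and Part 2 of Proposition~\ref{prop:dirac} all apply, and they give $q_t(L)=O(L_t^{-\varepsilon})$. By interpolation, the coefficient of $L^i$ in $q_t$ is $O(L_t^{-\varepsilon-i})$.

Each coefficient is therefore integrable against $dt/t$ on $[1,\infty)$. Setting $t_1=L^{2-\varepsilon/2}$, we have $L_t\ge L$ for $t\ge t_1$, so that
\[
\int_{t_1}^\infty|q_t(L)|\frac{dt}t=O(L^{-\varepsilon}).
\]

Moreover, $\int_1^\infty q_t(L)\frac{dt}t$ is a local term. For the coefficient of $L^2$ this is clear. The coefficient of $L$ is a linear form in the formal sum $\sum_j\ell_j[n_j]$, defined on the subspace of formal sums for which the integral converges. We extend it linearly to all formal sums of directions. The constant coefficient is treated in the same way, using $\sum_j[W_j]$.

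\emph{Step 3: conclusion.} We have $\log\lambda^2=\varphi(\lambda)-\int_1^\infty e^{-t\lambda^2}\frac{dt}t$, where
\[
\varphi(\lambda)=\int_0^1(e^{-t}-e^{-t\lambda^2})\frac{dt}t+\int_1^\infty e^{-t}\frac{dt}t
\]
is entire. By \eqref{eq:cheb}, $\Tr\varphi(M_L)$ is local up to an exponentially small error. Split the remaining integral at $t_1$, and put $s_1=\kappa^2t_1/L^2$. By \eqref{eq:short}, \eqref{eq:long} and Step 2,
\[
\int_1^\infty\Tr e^{-tM_L^2}\frac{dt}t
=\int_1^\infty q_t(L)\frac{dt}t+\frac{|\Omega|L^2}{2\pi\kappa^2}+2\fa_\Omega\log\frac L\kappa+Y(s_1)+O(L^{-\varepsilon}\log L).
\]
Part 3 of Proposition~\ref{prop:dirac} and \eqref{eq:KW} now yield
\[
\log Z_L=(\text{local term})-\frac{\fa_\Omega}2\log L+\frac{\mathcal E(\Omega)}{48}+O(L^{-\varepsilon}\log L).
\]
This is Theorem~\ref{thm:main}, after decreasing $\varepsilon$.\qed

\begin{rem}\label{rem:plus}
Even subgraphs of $G_L$ are the interfaces of the dual critical model, with spins on the faces of $G_L$ and spin $+$ on the outer face. The logarithms of the two partition functions differ by a local term. The theorem thus also holds for this model with $+$ boundary conditions.
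\end{rem}

\section{The Dirac operator: proof of Proposition \ref{prop:dirac}}\label{sec:dirac}

Write $\rho=|F'|$. In this section we allow in \eqref{eq:SC} any $A_0>0$ and any $\beta\in(-1,1)^p$ with $\sum\beta_j=-2$. The map $F$ may then fail to be injective, and $\Omega$ stands for the disc with the flat metric $\rho|dz|$. It still has straight sides and angles $\omega_j=\pi(1+\beta_j)$. All constants below are locally uniform in $(A_0,\beta)$.

\subsection{The inverse operator: proof of Part 1}

For a polygon or a wedge $X$, the operator $D_X$ is symmetric. Indeed, \eqref{eq:bc} cancels the boundary terms in the integration by parts. Cutting off at distance $r_0$ from a vertex, with a function $\chi$, creates an error at most
\[
\|\nabla\chi\|_2\,\|\Phi\|_{L^4(r\le2r_0)}\|\Psi\|_{L^4(r\le2r_0)},
\]
which tends to $0$ with $r_0$. In a wedge, the error from a cutoff at infinity also tends to $0$.

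On the unit disc, where $n=-z$, the equation $D\Phi=\Psi$ with condition \eqref{eq:bc} is solved by the Hermitian kernel
\[
\mathsf K(z,w)=\frac1{2\pi}
\begin{pmatrix}(1-z\bar w)^{-1}&(z-w)^{-1}\\-(\bar z-\bar w)^{-1}&-(1-\bar zw)^{-1}\end{pmatrix}.
\]
It is made of Cauchy kernels and their reflections, so that it maps $L^2$ to $H^1$. It is $O(|z-w|^{-1})$, so that it maps $L^{4/3}$ to $L^4$ by the Hardy--Littlewood--Sobolev inequality.

To $\Phi=(a,b)$ on $\Omega$ associate $\widetilde\Phi=(\sqrt{F'}\,a\circ F,\ \overline{\sqrt{F'}}\,b\circ F)$ on the disc. This preserves \eqref{eq:bc}, and
\[
D\widetilde\Phi=\rho\,\widetilde{D\Phi},\qquad
\|\Phi\|_4=\|\widetilde\Phi\|_4,\qquad
\|\Phi\|_2=\|\rho^{1/2}\widetilde\Phi\|_2,\qquad
\|\Phi\|_{4/3}=\|\rho\widetilde\Phi\|_{4/3}.
\]
Define $R$ by $\widetilde{R\Psi}=\mathsf K(\rho\widetilde\Psi)$. Then $R$ maps $L^{4/3}(\Omega)$ to $L^4(\Omega)$. On $L^2(\Omega)$ it is bounded, self-adjoint, and unitarily equivalent to $\rho^{1/2}\mathsf K\rho^{1/2}$. Its range lies in the domain of $D_\Omega$, and $D_\Omega R=1$. The symmetric operator $D_\Omega$ thus extends the self-adjoint operator $R^{-1}$, and the two are equal.

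Since all $\beta_j>-1$, we have $\rho\in L^q$ for some $q>2$. Each application of $\mathsf K\rho$ lowers the reciprocal of the integrability exponent by $\frac12-\frac1q$, until $L^\infty$ is reached. Since all $\omega_j<2\pi$, we also have $\rho^{-1}\le Cr^{-1/2}$. Hence, for some $N\ge2$,
\begin{equation}\label{eq:RN}
|(R^N\Psi)(x)|\le C\,r(x)^{-1/4}\|\Psi\|_2 .
\end{equation}
This shows that $R^N$ is Hilbert--Schmidt, and gives \eqref{eq:reg} for $j=0$.

Let $x^*$ be the mirror image of $x$ in a side. The formula $\Phi(x^*)=(\bar nb(x),na(x))$ extends an eigenfunction across that side, as a solution of $D\Phi=\lambda\Phi$. Interior estimates for $-\Delta\Phi=\lambda^2\Phi$ give the rest of \eqref{eq:reg}.\qed

\subsection{The heat trace: proof of Part 2}

Let $p_X(s,x)$ be the matrix trace of the kernel of $e^{-sD_X^2}$ at $(x,x)$. We first compute it in the wedge $W=\{re^{i\vartheta}:0<\vartheta<\omega\}$, by separation of variables as in \cite{Che}. The functions
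\[
\mathsf e_\nu(\vartheta)=(e^{i\nu\vartheta},\,ie^{-i\nu\vartheta}),\qquad
\nu=\nu_k=\Bigl(k+\frac12\Bigr)\frac\pi\omega-\frac12,\quad k\in\ZZ,
\]
satisfy \eqref{eq:bc} and form an orthogonal basis of $L^2((0,\omega);\CC^2)$. Note that $\nu_{-k-1}=-\nu_k-1$, and that $\nu_k>-\frac14$ for $k\ge0$. In polar coordinates, $D(g(r)\mathsf e_\nu)=-i(g'-\nu g/r)\mathsf e_{-\nu-1}$. For $\nu=\nu_k$ with $k\ge0$, the Bessel functions therefore satisfy
\[
D\bigl(J_\nu(\lambda r)\mathsf e_\nu\bigr)=i\lambda J_{\nu+1}(\lambda r)\mathsf e_{-\nu-1},\qquad
D\bigl(J_{\nu+1}(\lambda r)\mathsf e_{-\nu-1}\bigr)=-i\lambda J_\nu(\lambda r)\mathsf e_\nu .
\]
The Hankel transforms of orders $\nu$ and $\nu+1$ are unitary. So $D$ is essentially self-adjoint on the finite sums of modes whose transforms belong to $C_c^\infty(0,\infty)$. These sums are $O(r^{-1/4})$ at the vertex, and lie in the domain of the symmetric operator $D_W$. Hence $D_W$ is the self-adjoint closure. Weber's formula for the Bessel heat kernel gives
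\begin{equation}\label{eq:wedge}
p_W(s,x)=\frac{e^{-\xi}}{2\omega s}\sum_{k\ge0}\bigl(I_{\nu_k}(\xi)+I_{\nu_k+1}(\xi)\bigr),\qquad\xi=\frac{r^2}{2s}.
\end{equation}
For a half-plane $\nu_k=k$, and $\sum_{k\in\ZZ}I_k(\xi)=e^\xi$ gives $p_W=1/(2\pi s)$. In general $p_W\le Cs^{-1}(1+\xi^{-1/4})$. For $\xi\le1$ this follows from the power series of $I_\nu$. For $\xi\ge1$ it follows from the same identity, because $I_\nu$ decreases in $\nu\ge0$ and $e^{-\xi}I_{\nu_0}(\xi)$ is bounded.

We now use finite propagation speed \cite{CGT}. The domain of $D_X$ is stable under multiplication by bounded Lipschitz functions $\chi$, and $|[D,\chi]|\le|\nabla\chi|$. Thus $e^{i\tau D_X}$ propagates at speed at most one.

Suppose that $X$ and $X'$ agree within a fixed distance $d$ of $x$. For $s\le1$, a smooth cutoff of the Fourier transform gives $e^{-s\lambda^2}=g_1(\lambda)+g_2(\lambda)$, where $\hat g_1$ is supported in $[-d/2,d/2]$ and $|g_2(\lambda)|\le Ce^{-c/s}(1+\lambda^2)^{-N}$. The kernels of $g_1(D_X)$ and $g_1(D_{X'})$ agree near $x$. The diagonal of $(1+D_X^2)^{-N}$ is $O(1+r^{-1/2})$, by \eqref{eq:RN} for a polygon and by the bound on $p_W$ for a wedge. Therefore
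\begin{equation}\label{eq:compare}
|p_X(s,x)-p_{X'}(s,x)|\le C(1+r^{-1/2})e^{-c/s}.
\end{equation}

Compare $W$ with a half-plane at $r=1$, and rescale. This gives
\[
p_W(s,x)=\frac1{2\pi s}+\frac1s\,\mathsf q_\omega\Bigl(\frac r{\sqrt s}\Bigr),\qquad|\mathsf q_\omega(r)|\le Cr^{-1/2}e^{-cr^2}.
\]
Next compare $\Omega$ with $W_j$ in a small sector $U_j$ at the $j$-th vertex, and with a half-plane elsewhere. For any function $g$ with $|g|\le C(1+|\log r|)$ we obtain
\begin{equation}\label{eq:weighted}
\Tr\bigl(ge^{-sD_\Omega^2}\bigr)=\frac1{2\pi s}\int_\Omega g+\sum_j\frac1s\int_{U_j}g\;\mathsf q_{\omega_j}\Bigl(\frac r{\sqrt s}\Bigr)+O(e^{-c/s}).
\end{equation}

It remains to show that $\int_W\mathsf q_\omega=\fa(\omega)$. Take $s=1$, and insert the weight $e^{-(\cosh h-1)\xi}$ with $h>0$. We use \eqref{eq:wedge} and the formula $\int_0^\infty e^{-\xi\cosh h}I_\nu(\xi)\,d\xi=e^{-\nu h}/\sinh h$, valid for $\nu>-1$. By dominated convergence,
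\[
\int_W\mathsf q_\omega=\lim_{h\to0}\Bigl(\frac1{4\sinh\frac h2\,\sinh\frac{\pi h}{2\omega}}-\frac\omega{4\pi\sinh^2\frac h2}\Bigr)=\frac1{24}\Bigl(\frac\omega\pi-\frac\pi\omega\Bigr).
\]
Taking $g=1$ in \eqref{eq:weighted} ends the proof.\qed

\subsection{The determinant: proof of Part 3}\label{sec:det}

Precompose $F$ with an automorphism of the disc, and let $l_j$ be the logarithm of the modulus of its derivative at the new $j$-th prevertex. Then $\log A_0$ increases by $\frac12\sum_j\beta_jl_j$, and $\log A_j$ increases by $(1+\beta_j)l_j$. So $\mathcal E$ is unchanged, and we may assume that $z_1,z_2,z_3$ are the cube roots of unity.

We now keep all $z_j$ fixed and vary the angles, as Aurell and Salomonson did for the Laplacian \cite{AS}. Let $(\log A_0,\beta)$ move along a segment in the convex set of allowed parameters. Denote derivatives along it by dots, so that $\sum_j\dot\beta_j=0$, and put $g=\dot\rho/\rho$.

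The function $\rho^{1/2}$ varies analytically in $L^4$. Hence $\rho^{1/2}\mathsf K\rho^{1/2}$ varies analytically in operator norm. The eigenvalues of $D_\Omega$ are then piecewise analytic, with $\dot\lambda=-\lambda\langle\Phi,g\Phi\rangle$. The bounds of Part 1 allow us to sum over eigenvalues, and we obtain $\dot\Theta(s)=-2s\,\partial_s\Tr(ge^{-sD_\Omega^2})$. The derivative of $|\Omega|$ is $2\int_\Omega g$. By \eqref{eq:weighted},
\[
\dot Y(s)=\sum_j\frac2s\int_{U_j}g\;\mathsf q_{\omega_j}\Bigl(\frac r{\sqrt s}\Bigr)+\dot\fa_\Omega\log s+O(e^{-c/s}).
\]

Near $z_j$ we have $r\sim A_j|z-z_j|^{1+\beta_j}/(1+\beta_j)$, and therefore
\[
g=\frac{\dot A_j}{A_j}+\frac{\dot\beta_j}{1+\beta_j}\bigl(\log r-\log A_j+\log(1+\beta_j)\bigr)+o(1).
\]
Rescale $r$ by $\sqrt s$. The total coefficient of $\log s$ is
\[
\dot\fa_\Omega+\sum_j\frac{\fa(\omega_j)\dot\beta_j}{1+\beta_j}=\frac1{12}\sum_j\dot\beta_j=0 .
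\]
So, uniformly along the segment, $\dot Y(s)$ tends as $s\to0$ to
\begin{equation}\label{eq:variation}
2\sum_j\fa(\omega_j)\Bigl(\frac{\dot A_j}{A_j}-\frac{\dot\beta_j\log A_j}{1+\beta_j}\Bigr)+\sum_j\mathsf h(\beta_j)\dot\beta_j ,
\end{equation}
where $\mathsf h(\beta)=\frac2{1+\beta}\bigl(\fa(\omega)\log(1+\beta)+\int_W\mathsf q_\omega\log r\bigr)$ and $\omega=\pi(1+\beta)$.

The definition of $A_j$ gives $\sum_j(\dot\beta_j\log A_j-\beta_j\dot A_j/A_j)=2\dot A_0/A_0$. Since $-24\,\fa(\omega_j)=\frac1{1+\beta_j}-1-\beta_j$, the first term of \eqref{eq:variation} equals $-\dot{\mathcal E}/12$. Consequently
\[
Y(0^+)+\frac{\mathcal E}{12}-\sum_j\int_0^{\beta_j}\mathsf h
\]
does not depend on $(A_0,\beta)$. Evaluate it at $A_0=1$ and $\beta=(-\frac23,-\frac23,-\frac23,0,\dots,0)$. The points $z_4,\dots,z_p$ then play no role, so that it is an absolute constant. We distribute this constant among the corners using $\sum_j\beta_j=-2$. Finally, $Y(s)-Y(0^+)=O(e^{-c/s})$ by Part 2.\qed

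\section{The inverse Kac--Ward operator: proof of Theorem \ref{thm:conv}}\label{sec:conv}

The proof uses the following two lemmas.

\begin{lem}\label{lem:stab}
Uniformly in $L$, every $\psi\in\mathcal H_L$ satisfies $\|\psi\|_{L^4}\le C\|D_L\psi\|_{L^{4/3}}$.
\end{lem}

\begin{lem}\label{lem:half}
Let $X=\{x:x\cdot n\ge0\}$, with $|n|=1$, be a half-plane whose boundary contains a non-zero point of $\Lambda$. There is a function $\psi_n$ on the oriented edges contained in $X$ such that
\[
M_X\psi_n=0,\qquad\psi_n(y)=(1,n)+O(e^{-c\,y\cdot n}).
\]
\end{lem}

We first deduce the theorem, and prove the lemmas afterwards.

\subsection{End of the proof of Theorem \ref{thm:conv}}

The projection onto $\mathcal H_L$ is bounded on $L^{4/3}$, and all functions of $\mathcal H_L$ are supported in a fixed bounded set. By Lemma~\ref{lem:stab}, $R_L$ is thus uniformly bounded from $L^{4/3}$ or $L^2$ to $L^4$ or $L^2$.

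\emph{Step 1: eigenfunctions.} Let $D_\Omega\Phi=\lambda\Phi$, with $\Phi=(a,b)$ of norm one. We write $\lesssim$ for an inequality up to a factor $C(1+|\lambda|)^C$, and we show that
\begin{equation}\label{eq:eigen}
\|(R_L-R)\Phi\|_2\lesssim\delta^{1/8}.
\end{equation}
Define the corrector $\Phi_1=-\Mh(0)^{-1}(1-P)\mathcal D\Phi$, the inverse being taken on the range of $1-P$. Taylor's formula, Proposition~\ref{prop:symbol} and \eqref{eq:reg} give
\begin{equation}\label{eq:taylor}
\bigl|M\bigl[(\Phi+\delta\Phi_1)(\delta\,\cdot)\bigr](y)-\kappa\delta\lambda\Phi(\delta y)\bigr|\lesssim\delta^2r^{-9/4}\qquad\text{when }r=r(\delta y)\ge C\delta .
\end{equation}

Translate $\psi_{n_j}$ to the $j$-th side of $L\Omega$. Let $\zeta_j(y)=\psi_{n_j}(y)-(1,n_j)$ if $\delta y$ is within distance $\delta^{3/4}$ of the $j$-th side of $\Omega$, and $\zeta_j(y)=0$ otherwise. Put $r_0=\delta^{1/2}$. Let $\chi$ vanish for $r\le r_0$ and equal $1$ for $r\ge2r_0$, with $|\nabla\chi|\le C/r_0$. On the edges of $G_L$, define
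\[
\psi'(y)=(\Phi+\delta\Phi_1)(\delta y)+a(\delta y)\sum_j\zeta_j(y),\qquad\psi(y)=\chi(\delta y)\psi'(y).
\]
Here $\Phi$ is extended by reflection when $\delta y$ lies slightly outside $\Omega$. For large $L$, the supports of the $\zeta_j$ are disjoint in the region $r\ge r_0/2$. Let $d$ be the distance to $\partial\Omega$. In that region there are two cases.
\begin{itemize}
\item Suppose that $d\ge C\delta$. Then $M_L$ acts as $M$, and \eqref{eq:taylor} applies. Also $M\zeta_j=0$, up to a truncation error $O(\exp(-c\delta^{-1/4}))$. The boundary layer thus contributes through the variation of $a$ only, by an amount $\lesssim\delta r^{-5/4}e^{-cd/\delta}$.
\item Suppose that $\delta y$ is within $O(\delta)$ of the $j$-th side. By \eqref{eq:bc} and \eqref{eq:reg}, $|\psi'-a\psi_{n_j}|\lesssim\delta r^{-5/4}$. Since $\psi_{n_j}$ is bounded and is annihilated there by $M_L$, we get $|M_L\psi'|\lesssim\delta r^{-5/4}$.
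\end{itemize}
Adding the effect of $\chi$, and viewing $\Phi$ again as zero outside $\Omega$, we find
\[
|D_L\psi-\lambda\Phi|\lesssim\bigl(\delta r^{-9/4}+r^{-5/4}e^{-cd/\delta}\bigr)\mathbf 1_{r\ge r_0/2}+r_0^{-1}r^{-1/4}\mathbf 1_{r\le3r_0}.
\]
The $L^{4/3}$ norms of these three terms are $O(\delta r_0^{-3/4})$, $O(\delta^{3/4}r_0^{-1/2})$ and $O(r_0^{1/4})$. All are $O(\delta^{1/8})$. Similarly,
\[
\|\psi-\Phi\|_2\lesssim\delta r_0^{-1/4}+\delta^{1/2}+r_0^{3/4}.
\]
Now $\lambda(R_L-R)\Phi=\psi-\Phi-R_L(D_L\psi-\lambda\Phi)$ and $|\lambda|\ge1/\|R\|$. This proves \eqref{eq:eigen}.

\emph{Step 2: the rest of the spectrum.} Let $\Pi$ be the projection onto the eigenfunctions of $D_\Omega$ with $|\lambda|\le E$, where $E\ge1$. Their number is $O(E^{2N})$, so that \eqref{eq:eigen} gives $\|(R_L-R)\Pi\|\le C\delta^{1/8}E^C$. We also have $\|R(1-\Pi)\|\le1/E$. It remains to bound $\|R_L(1-\Pi)\|=\|(1-\Pi)R_L\|$.

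Let $\psi=R_L\Psi$ with $\|\Psi\|_2\le1$, and let $C\delta\le d_0\le1$. Take a new cutoff $\chi$, supported in $\Omega\cap\{d\ge d_0\}$ and equal to $1$ on $\Omega\cap\{d\ge2d_0\}$, with $|\nabla\chi|\le C/d_0$. Sample it on cells. Since $\|\psi\|_4\le C$, H\"older's inequality gives $\|\psi-\chi\psi\|_2\le Cd_0^{1/4}$. Since $M=M_L$ near the support of $\chi$, we have $\|M(\chi\psi)\|_2\le C\delta/d_0$.

Let $\Phi$ be the convolution of $P\chi\psi$ with the uniform probability measure on $\delta Q$. It is an $H^1$ function with compact support in $\Omega$. By the comparison \eqref{eq:laplace} with the Laplacian,
\[
\|\Phi-\chi\psi\|_2\le C\delta/d_0,\qquad\|D\Phi\|_2\le C/d_0 .
\]
Thus $\|(1-\Pi)\Phi\|_2\le C/(d_0E)$, and altogether
\[
\|R_L-R\|\le C\Bigl(\delta^{1/8}E^C+d_0^{1/4}+\frac\delta{d_0}+\frac1{d_0E}\Bigr).
\]
We conclude by taking $E=\delta^{-\gamma}$ and $d_0=\delta^{\gamma/2}$, with $\gamma>0$ small.\qed

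\subsection{A uniform estimate: proof of Lemma \ref{lem:stab}}

In lattice units the claim is $\|\psi\|_{\ell^4}\le C\|f\|_{\ell^{4/3}}$, where $f=M_L\psi$. Extend $\psi$ by zero, and write $M\psi=f+g$. The function $g$ lives on edges outside $G_L$, at bounded distance from $\partial(L\Omega)$. Since $S\psi$ is supported on $G_L$, inequality \eqref{eq:accretive} gives
\begin{equation}\label{eq:g}
\|g\|_{\ell^2}^2\le\|M\psi\|_{\ell^2}^2\le2\Re\langle S\psi,f\rangle\le2\|\psi\|_{\ell^4}\|f\|_{\ell^{4/3}} .
\end{equation}

By Proposition~\ref{prop:symbol}, $\psi$ is the convolution of $f+g$ with a kernel which is $O(1/(1+|y|))$. We use Adams' trace inequality \cite[Section 7.2]{AH}: if a measure $\mu$ on $\RR^2$ gives mass at most $Cr$ to every ball of radius $r$, then convolution with $1/|x|$ is bounded from $L^{4/3}(\RR^2)$ to $L^2(\mu)$. By duality, it is then bounded from $L^2(\mu)$ to $L^4(\RR^2)$.

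Lebesgue measure on a neighbourhood of $\partial(L\Omega)$ of bounded width satisfies this hypothesis, uniformly in $L$. Applying it to $g$, and the Hardy--Littlewood--Sobolev inequality to $f$, we get
\[
\|\psi\|_{\ell^4}\le C\|f\|_{\ell^{4/3}}+C\|g\|_{\ell^2}.
\]
Together with \eqref{eq:g}, this proves the lemma.\qed

\subsection{The half-plane: proof of Lemma \ref{lem:half}}

Choose a basis $y_1',y_2'$ of $\Lambda$ with $y_1'\cdot n=0$ and $y_2'\cdot n>0$. We work with $y_1'$-periodic functions, that is, with sequences $(\psi_j)_{j\in\ZZ}$ in $\CC^m$. On these, $M$ acts by convolution. Its symbol $\mathsf M(w)$ is a Laurent polynomial, which for $|w|=1$ is the restriction of $\Mh$ to a circle through $k=0$.

By Proposition~\ref{prop:symbol}, for small $\gamma>0$ the only zero of $\det\mathsf M$ in $e^{-2\gamma}\le|w|\le e^{2\gamma}$ is a double zero at $w=1$. At that point $\mathsf M^{-1}$ has a simple pole.

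\emph{Existence.} Let $\ell^2_\pm$ be the space of functions on the edges of $X$ such that $(e^{\mp\gamma j}\psi_j)_j\in\ell^2$. Up to finitely many rows and the same columns, $M_X$ is a block Toeplitz operator. By the Gohberg--Krein theorem \cite{BS}, it is Fredholm on $\ell^2_\pm$, and its index is given, up to a fixed sign, by the winding number of $\det\mathsf M$ on $|w|=e^{\pm\gamma}$. Because of the double zero, the two indices differ by $2$.

Since $M_X$ is Hermitian, the two indices are opposite. The one on $\ell^2_+$ equals
\[
\dim\ker M_X|_{\ell^2_+}-\dim\ker M_X|_{\ell^2_-},
\]
which is non-negative because $\ell^2_-\subset\ell^2_+$. It is therefore $1$, and there is $\psi\ne0$ in $\ell^2_+$ with $M_X\psi=0$. The kernel is stable under $\mathcal C$, so that we may take $\mathcal C\psi=\psi$.

Extend $\psi$ by zero. Then $g=M\psi$ has finite support, and for $|w|>e^\gamma$,
\begin{equation}\label{eq:gen}
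\mathsf M(w)\sum_j\psi_jw^{-j}=\sum_jg_jw^{-j}.
\end{equation}
The series on the left thus continues to $|w|>e^{-2\gamma}$, with at most a simple pole at $w=1$, whose residue lies in $\ker\Mh(0)$. Hence $\psi_j=(a,b)+O(e^{-\gamma j})$ for some $(a,b)\in\CC^2$. The symmetry $\mathcal C\psi=\psi$ gives $b=\bar a$.

\emph{Direction at infinity.} Let $\chi(y)=\chi_0(y\cdot n/K)$, where $\chi_0$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then $M_X(\chi\psi)$ is supported where $y\cdot n\asymp K$, and it is $O(1/K)$. By Part 2 of Proposition~\ref{prop:symbol},
\[
PM_X(\chi\psi)(y)=\frac\kappa K\,\chi_0'\Bigl(\frac{y\cdot n}K\Bigr)\,(-\bar nb,\,na)+O(K^{-2}).
\]
On that support, $S(\chi\psi)=\chi\,(a,-b)+O(1/K)$. Put $\kappa'=\kappa/(y_2'\cdot n)>0$. Using $\int\chi_0\chi_0'=-\frac12$, we find as $K\to\infty$ that
\[
\langle\chi\psi,M(\chi\psi)\rangle\to-i\kappa'\Im(na\bar b),\qquad
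\langle S(\chi\psi),M(\chi\psi)\rangle\to\kappa'\Re(na\bar b).
\]
The first scalar product is real, so that $na\bar b=na^2$ is real. Inequality \eqref{eq:accretive} also holds on the quotient by $y_1'$. Applied to the second scalar product, it gives $2\kappa'na^2\ge\|g\|^2$. Moreover $g\neq0$, by \eqref{eq:gen} and $\psi\ne0$.

Thus $na^2>0$, which means that $a\ne0$ and $b=\bar a=na$. The function $\psi_n=\psi/a$ has the required properties.\qed

\end{document}
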